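# Universal two-phase structure of the nonlinear stage of modulational instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the nonlinear stage of modulational instability (MI) for the focusing nonlinear Schrödinger (NLS) equation on the line, for localized perturbations of small amplitude $\varepsilon$ of a constant background. The background survives up to an explicit curve in the $xt$-plane, at times of order $\log(1/\varepsilon)$, where it breaks into breathers. Beyond this curve the solution is a modulated *two-phase* (genus-two) wave, whose modulation is the same for every shape of the perturbation. The error is $O\big((t\log(1/\varepsilon))^{-1/2}\big)$, uniformly in $\varepsilon$ and up to $t=\infty$. The modulated elliptic wave of Biondini and Mantzavinos is the degenerate limit of this state, and it is accurate only when $t\gg\log(1/\varepsilon)$.

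## Introduction

A uniform wave train in a focusing medium amplifies long-wave disturbances. This effect, modulational instability, occurs in water waves, optics, plasmas and condensates [1], and its standard model is the focusing NLS equation. Linearization describes a disturbance only while it is small. The subsequent evolution is called the nonlinear stage of MI.

Biondini and Mantzavinos [2,3] studied this stage with the inverse scattering transform of [4]. They showed that a fixed localized perturbation without discrete spectrum produces, as $t\to\infty$, a wedge filled by a modulated elliptic wave, with error $O(t^{-1/2})$. The modulation, found earlier in Whitham theory [5], is independent of the perturbation. The wedge has since been observed in optical fibers [6]. The analysis has been extended to data with an eigenvalue [7], to the edges of the wedge [8] and to coupled equations [9].

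These asymptotic results keep the perturbation fixed. An instability, however, concerns *small* perturbations, and one of size $\varepsilon$ becomes visible at $t\approx\frac12\log(1/\varepsilon)$. The results above do not describe that time scale, nor do they say when the elliptic wave sets in. For periodic perturbations, Grinevich and Santini [10] found recurring Akhmediev breathers on this scale. On the line, the competition between breathers and the wedge was examined in [11].

In this work we obtain asymptotics on the line that are uniform in the amplitude. We show that *the universal state produced by a weak perturbation has two phases*. It is born as a breather, and its second phase fades only like $(\log(1/\varepsilon)/t)^{1/2}$. No assumption on the discrete spectrum is needed. We state the results first and prove them in the Appendices.

## The NLS equation and weak perturbations

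After scaling the background to one, the problem is
$$
iq_t+q_{xx}+2(|q|^2-1)q=0,\qquad q(x,0)=1+\varepsilon f(x). \tag{1}
$$
Here $f\not\equiv0$ is a fixed smooth complex function which, with all its derivatives, decays faster than every exponential. The solution is global in $1+H^1$ [12, Theorem 1], and the usual weighted energy estimates keep $q-1$ in the Schwartz class. We take $t>0$ and $x\ge0$; negative $x$ is covered by $f(x)\mapsto f(-x)$. The constants $c,C>0$ never depend on $\varepsilon,x,t$.

The Lax pair is
$$
\phi_x=(ik\sigma_3+Q)\phi,\qquad \phi_t=\big(-2ik^2\sigma_3-2kQ+i\sigma_3(Q_x+|q|^2-1)\big)\phi,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
$$
Let $B$ be the *left half of the unit circle*, oriented from $-i$ to $i$. With cuts along $B$, put
$$
\lambda=(k^2+1)^{1/2}\sim k,\qquad \theta=\lambda(x-2kt),\qquad E=\Big(\frac{k+i}{k-i}\Big)^{\sigma_1/4}\to I\quad(k\to\infty).
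$$
Subscripts $\pm$ on functions denote boundary values from the left and right. We write $Y^*(k)=Y(\bar k)^\dagger$ and
$$
U(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix},\quad L(w)=\begin{pmatrix}1&0\\w&1\end{pmatrix},\quad W(w)=\begin{pmatrix}0&w\\-1/w&0\end{pmatrix}.
$$

The Jost solutions $\phi^L,\phi^R$ behave like $Ee^{i\theta\sigma_3}$ as $x\to-\infty,+\infty$ for real $k$. The decay of $f$ makes $\phi^{L,R}E^{-1}$ entire in $k$. So both are analytic off $B$, with $\det\phi=1$, $\phi^*\phi=I$, and $\phi_+=\phi_-(-i\sigma_1)$ on $B$.

The scattering matrix $A=(a_{ij})$ is defined by $\phi^L=\phi^RA$. It is the $x$-ordered exponential of
$$
\varepsilon\, e^{-i\lambda x\sigma_3}E^{-1}\begin{pmatrix}0&f\\-\bar f&0\end{pmatrix}Ee^{i\lambda x\sigma_3}.
$$
On any horizontal strip with neighborhoods of $\pm i$ removed, the Neumann series and integration by parts give, for every $j$,
$$
a_{22}=1+O(\varepsilon),\qquad a_{12}=-a_{21}^*=O\big(\varepsilon(1+|k|)^{-j}\big),\qquad r:=-\frac{a_{12}}{a_{22}}=-\frac{\varepsilon F}{\lambda}+O(\varepsilon^2), \tag{2}
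$$
where
$$
F(k)=\int_{\mathbb R}e^{-2i\lambda x}\,(k\operatorname{Re}f+i\lambda\operatorname{Im}f)\,dx .
$$
The estimate for $a_{22}$ also holds above the strip. The values of $F$ on the two sheets of $\lambda$ determine $f$, so $F\not\equiv0$. As usual [3,4], for $k\to\infty$ in the upper half-plane $\mathbb C^+$,
$$
M:=\phi^RU(-r)e^{-i\theta\sigma_3}=(\phi^R_1,\phi^L_2/a_{22})e^{-i\theta\sigma_3}=I+O(1/k),\qquad q=-2i\lim kM_{12}. \tag{3}
$$

The natural variables are
$$
N=\log(1/\varepsilon),\qquad s=\frac{x}{4t},\qquad \ell=\frac N{2t}.
$$
For $s<\sqrt2$, the phase $\theta$ has the stationary point $k_s=\frac12(s+i\sqrt{2-s^2})$, where $\theta=2t\lambda^3/k$. One finds
$$
(\theta(k_s)/t)^2=2s^4+10s^2-1-2is(2-s^2)^{3/2},
$$
which has modulus $u^3$ with $u=\sqrt{1+4s^2}$. Hence
$$
\ell_c(s):=-\operatorname{Im}\theta(k_s)/t=\tfrac14(3-u)^{3/2}(1+u)^{1/2}. \tag{4}
$$
We set $\ell_c=0$ for $s\geq\sqrt2$ and call $G=\varepsilon e^{2t\ell_c(s)}$ the gain. The range $G>1$, together with its limit $t/N\to\infty$, corresponds to
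$$
\mathcal D=\{(s,\ell):\ 0\le s<\sqrt2,\ \ 0\le\ell<\ell_c(s)\}\setminus\{(0,0)\}.
$$

## Modulation equations for weak perturbations

The wave has branch points $\pm i$, $\alpha=\alpha_1+i\alpha_2$, $\beta=\beta_1+i\beta_2$, $\bar\alpha$ and $\bar\beta$, where $0\le\beta_2\le\alpha_2$. Put
$$
P=(k-\alpha)(k-\bar\alpha)(k-\beta)(k-\bar\beta),\qquad h'=-4\sqrt P/\lambda,
$$
with $\sqrt P\sim k^2$ cut from $\beta$ to $\alpha$ and along the conjugate arc. The modulation equations are
$$
\alpha_1+\beta_1=s,\qquad \alpha_2^2+\beta_2^2+2\alpha_1\beta_1=1, \tag{5}
$$
$$
\Delta:=2\int_\beta^\alpha h'_-\,dk\in(0,\infty),\qquad -\operatorname{Im}\int_{\beta_1}^{\beta}h'\,dk=\ell . \tag{6}
$$
*They do not involve $f$.*

**Proposition 1.** *For $(s,\ell)\in\mathcal D$ with $s>0$, Eqs. (5)–(6) have exactly one solution with $\alpha_1,\beta_1>0$. It extends continuously to $\mathcal D$ and is real analytic where $\ell>0$. At $s=0$ it is given by*
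$$
\alpha_1=\beta_1=0,\qquad \alpha_2^2+\beta_2^2=1,\qquad \ell=\mathbf E(m)-(1-m)\mathbf K(m),\qquad m=4\alpha_2^2\beta_2^2, \tag{7}
$$
*where $\mathbf K,\mathbf E$ are the complete elliptic integrals. Throughout $\mathcal D$ we have $\beta_2<\alpha_2$ and $\alpha\ne i$. Locally uniformly, $\beta_2^2\asymp\ell$, and $\alpha(s,\ell)=\alpha(s,0)+O(\ell)$ for $s>0$. There is a unique arc $\Gamma$ from $\beta$ to $\alpha$ in $\mathbb C^+\setminus B$ along which $h'dk$ is real.*

At $\ell=0$ the point $\beta$ is real, and (5)–(6) reduce to the elliptic modulation equations of [2,3].

From now on $\sqrt P$ is cut along $\Gamma\cup\bar\Gamma$. Let $J=[\bar\beta,\beta]$, and orient $\bar\Gamma\cup J\cup\Gamma$ from $\bar\alpha$ to $\alpha$. For real $\Omega_1,\Omega_2$, let $Y(k)$ be analytic off this arc and $B$, tend to $I$ at infinity, and have at most inverse fourth-root singularities at the branch points. Its jumps are
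$$
Y_-^{-1}Y_+=-i\sigma_1\ \text{ on }B,\qquad W(e^{i\Omega_1})\ \text{ on }\Gamma\cup\bar\Gamma,\qquad e^{-i\Omega_2\sigma_3}\ \text{ on }J. \tag{8}
$$
Appendix C shows that $Y$ always exists. The *two-phase wave* is
$$
\mathcal Q(\alpha,\beta;\Omega_1,\Omega_2)=-2i\lim_{k\to\infty}kY_{12}.
$$
This is the usual Riemann–Hilbert description of a genus-two NLS wave, with two of its three cuts superimposed. Its expression in theta functions can be found in [13].

It remains to give the phases. Let $\mathcal X\subset\mathcal D$ be the set where $F$ has a zero on $\Gamma$, endpoints included. It is relatively closed and has measure zero (Appendix B). For a real Gaussian $f$ it is empty, because $F$ then vanishes only at $k=0$. Off $\mathcal X$, put $R=\lambda\sqrt P$ and
$$
h(k)=\int_i^kh',\qquad g(k)=\frac{R(k)}{2\pi i}\int\frac{\omega(z)\,dz}{R_+(z)(z-k)},\qquad
\omega=\begin{cases}\varphi_1+i\log(r/\varepsilon)&\text{on }\Gamma,\\ \varphi_1-i\big(\log(r/\varepsilon)\big)^*&\text{on }\bar\Gamma,\\ \varphi_2&\text{on }J,\\ -i\log|a_{22}|^2&\text{on }(\beta_1,\infty).\end{cases} \tag{9}
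$$
The real numbers $\varphi_1,\varphi_2$ are fixed by the linear equations $\int z^j\omega\,dz/R_+=0$, $j=0,1$. Finally,
$$
\Omega_0=\lim_{k\to\infty}(th+g-\theta),\qquad \Omega_1=2t\operatorname{Re}h(\alpha)+\varphi_1,\qquad \Omega_2=t\Delta+\varphi_2 . \tag{10}
$$
All three phases are real. The shape $f$ enters only through the offsets $g(\infty)$, $\varphi_1$ and $\varphi_2$.

## Nonlinear stage of MI

To describe the onset we also need the breather $\mathcal B(k_s,\kappa)=-2i\lim kY^{\rm br}_{12}$. Here $Y^{\rm br}$ has the same jump, normalization and growth at $\pm i$ as $E$, and satisfies $(Y^{\rm br})^*Y^{\rm br}=I$. Its only poles are $k_s$ and $\bar k_s$, and $Y^{\rm br}U(\kappa/(k-k_s))$ is regular at $k_s$.

As a function of $(x',t')$, the expression $\mathcal B(k_s,\kappa e^{2i\theta(x',t',k_s)})$ is the one-soliton solution on the background with eigenvalue $k_s$ [4]. At $s=0$ it is the Akhmediev breather of the most unstable mode.

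**Theorem.** *Let $q$ solve (1).*

*(i) Linear region. There is $c_0>0$ such that $|q-1|\le CG$ whenever $G\le c_0$.*

*(ii) Onset layer. Fix $s_0<\sqrt2$ and $C_0>0$. If $\varepsilon$ is small, $s\le s_0$ and $c_0\le G\le C_0\sqrt t$, then*
$$
q=\mathcal B(k_s,\kappa)+O(1/N),\qquad \kappa=\frac{r(k_s)e^{2i\theta(k_s)}}{2\pi i}\Big(\frac{i\pi}{\theta''(k_s)}\Big)^{1/2},
$$
*with the square root taken in $\mathbb C^+$.*

*(iii) Two-phase region. For each compact $\mathcal K\subset\mathcal D\setminus\mathcal X$ there are $\varepsilon_0,C>0$ such that*
$$
\big|\,q(x,t)-e^{-2i\Omega_0}\mathcal Q(\alpha,\beta;\Omega_1,\Omega_2)\big|\le\frac{C}{\sqrt{t\log(1/\varepsilon)}} \tag{11}
$$
*for all $0<\varepsilon\le\varepsilon_0$ and all $(x,t)$ with $(s,\ell)\in\mathcal K$.*

Part (iii) is the main result. The set $\mathcal K$ may reach the edge $\ell=0$. Thus (11) covers $\varepsilon\to0$ with $t\asymp N$, the limit $t\to\infty$ at fixed small $\varepsilon$, and every regime in between.

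By (ii), wherever $F(k_s)\neq0$ the perturbation reaches order one when
$$
2t\,\ell_c(x/4t)=\log(1/\varepsilon)+\tfrac12\log\log(1/\varepsilon)+O(1).
$$

## The two-phase wave region

We now compare (11) with the elliptic description. Let $\mathcal Q^{\rm ell}(\alpha;\Omega_1)$ be the elliptic wave obtained from (8) by using the jump $W(e^{i\Omega_1})$ on $J$ as well. This removes the branch points $\beta$ and $\bar\beta$.

**Corollary.** *(a) In the setting of (iii),*
$$
q=e^{-2i\Omega_0}\mathcal Q^{\rm ell}(\alpha;\Omega_1)+O\big(\sqrt{N/t}\,\big).
$$

*(b) Fix $(s,\ell)\in\mathcal D\setminus\mathcal X$ with $\ell>0$, and let $(x_\varepsilon,t_\varepsilon)$ be the corresponding point. For every sufficiently large fixed $T$,*
$$
\lim_{\varepsilon\to0}\ \max_{0\le x-x_\varepsilon,\ t-t_\varepsilon\le T}|q(x,t)|=1+\alpha_2+\beta_2 .
$$

*Proof.* (a) Both waves are bounded, so we may assume that $\beta_2$ is small. The matrix $Y(Y^{\rm ell})^{-1}$ is analytic off $J$. By (16) below it is bounded on the circle $|k-\beta_1|=2\beta_2$. Its $1/k$ coefficient is therefore $O(\beta_2)=O(\sqrt\ell)$.

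(b) In the window, $\alpha$ and $\beta$ vary by $O(1/N)$. By (2), $\varphi_1$ and $\varphi_2$ converge locally uniformly to continuous functions of $(s,\ell)$, so they vary by $o(1)$. The quantities $2t\operatorname{Re}h(\alpha)$ and $t\Delta$ are affine in $(x,t)$ up to $O(1/N)$.

Their linear part is invertible. Suppose that $\partial=c_1\partial_x+c_2\partial_t$ annihilates both. Since $2t\operatorname{Im}h(\alpha)=-N$ is constant, $\partial(th)$ changes sign across $B,\Gamma,\bar\Gamma$ and has no jump on $J$. Then $\partial(th)/R$ is entire and $O(1/k)$, so it vanishes. But $\partial(th)=c_1k-2c_2k^2+O(1)$, so $c_1=c_2=0$.

Hence $(\Omega_1,\Omega_2)$ comes within $o(1)$ of every point of the torus. Now apply (11) and Lemma 2. ∎

For fixed small $\varepsilon$, part (a) gives the elliptic wave and the rate $t^{-1/2}$ of [2,3]. Part (b) shows that the factor $\sqrt N$ cannot be removed: for $s>0$ and small $\ell$, the true peaks exceed the elliptic envelope $1+\alpha_2(s,0)$ by $\beta_2+O(\ell)\asymp\sqrt{N/t}$.

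On the axis $x=0$ the law is explicit. By (7), off $\mathcal X$ the limiting peak amplitude is
$$
1+\sqrt{1+\sqrt m},\qquad\text{where}\quad 2t\,[\mathbf E(m)-(1-m)\mathbf K(m)]=\log(1/\varepsilon).
$$
It starts at the Akhmediev value $1+\sqrt2$ and decreases to $2$. The elliptic waves of [2,3] never exceed $2$.

## Discussion

We have shown that weak localized perturbations of any shape produce the same modulated two-phase wave, on the scale $x,t\sim\log(1/\varepsilon)$ and beyond. The breather and the elliptic wedge are the two ends of this one state. The breather does not come from the discrete spectrum, since $a_{22}(k_s)=1+O(\varepsilon)$ by (2). This agrees with the conclusion of [2] that the continuous spectrum drives the instability.

The proof uses the Deift–Zhou method [14] and borrows several ideas. Placing the logarithm of a small scattering quantity in the phase function goes back to the collisionless shock analysis of [15]. Enclosing unknown eigenvalues in a region where they are harmless follows [16]. Transitions from genus zero to genus two occur in the semiclassical NLS equation [17], with a row of breathers at the breaking curve [18]. Two-phase lattices also arise when dam-break flows collide [19]. What is new here is the modulation (5)–(6), its global solution, and the uniform estimate (11).

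The theorem requires $\varepsilon$ to be small. It does not resolve the set $\mathcal X$, the corners $(0,0)$ and $(\sqrt2,0)$ of $\mathcal D$, or the thin zone between (ii) and (iii), where we expect further rows of breathers.

## Appendix A: Proof of Proposition 1

Equations (5) say that $P=k^4-2sk^3+(1+s^2)k^2+p_1k+p_0$ with $p_0,p_1$ real. Equivalently, $h'=-4(k-s)+O(k^{-2})$.

Consider all solutions of (5) with $\alpha_1,\beta_1\ge0$ and $0\le\beta_2\le\alpha_2$. They form a compact set, on which $\beta_2^2\le\frac12$ and $\alpha_2^2\ge(2-s^2)/4$. We regard the second equation of (6) as the definition of $\ell$. Until $\Gamma$ is found, we use straight cuts.

**Step 1: two formulas.** For $k=\beta_1+iy$ with $0\le y<\beta_2$,
$$
h'=-4\,(\beta_2^2-y^2)^{1/2}\big((k-\alpha_1)^2+\alpha_2^2\big)^{1/2}/\lambda .
$$
The second radicand has real part at least $\alpha_2^2-y^2$. Also $\lambda^2$ is bounded and has real part at least $\frac12$. Therefore
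$$
-\operatorname{Re}h'\ge c|h'|\ge c\sqrt{(\beta_2^2-y^2)(\alpha_2^2-y^2)} . \tag{12}
$$
So $\ell$ is continuous on the compact set, and $\ell\asymp\beta_2^2$.

On the positive imaginary axis, for $\alpha_1,\beta_1>0$,
$$
\sqrt{P(iy)}=(|\alpha|^2-y^2-2i\alpha_1y)^{1/2}\,(|\beta|^2-y^2-2i\beta_1y)^{1/2}. \tag{13}
$$
The argument of each factor decreases strictly from $0$ to $-\pi/2$. Since $h'$ has no residue at infinity, $\oint_Bh'+\Delta-\bar\Delta=0$. Collapsing the loop onto $[-i,i]$ gives
$$
\operatorname{Im}\Delta=8\mu,\qquad \mu:=\operatorname{Re}\int_0^1\frac{\sqrt{P(iy)}}{\sqrt{1-y^2}}\,dy .
$$
The function $\mu$ extends continuously to the compact set.

**Step 2: the level set.** Suppose that $\alpha\ne\beta$ lie in the open first quadrant and that $\Delta$ is real. Then
$$
v=\ell+\operatorname{Im}\int_0^kh'
$$
is single valued, vanishes at $\alpha$ and $\beta$, and changes sign across the cut. So $|v|$ is subharmonic in the simply connected domain $\mathbb C^+\setminus B$, and its zero set contains no closed curve. In the quadrant this zero set is smooth, except that three arcs meet at $\alpha$ and three at $\beta$.

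We count its ends on the boundary of the quadrant.

- On the real axis $v=\ell>0$, so there are none.
- By (13), $v(iy)$ first decreases and then increases on $(0,1)$, and it increases for $y>1$. Also $v(i)=v(0)=\ell$, because $\mu=0$. This allows at most two ends $iy_1,iy_2$, both in $(0,i)$.
- At infinity $\int h'=-2(k-s)^2+\text{const}+O(1/k)$, with real coefficients. This gives two ends, toward $+\infty$ and $s+i\infty$.

Two trivalent vertices in different trees would need six ends. Hence a unique edge $\Gamma$ joins $\beta$ to $\alpha$. All four ends occur, and the quadrant is divided into four faces.

Move the cut to $\Gamma$. Then $v$ has one sign in the two faces adjacent to $\Gamma$. It has the opposite sign in the other two faces, of which one touches only $\alpha$ and the other only $\beta$. By the Cauchy–Riemann equations, $\Delta=-\oint_\Gamma\partial_nv\,|dk|$ with $n$ the outward normal. Thus
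$$
\Delta>0\iff v<0\text{ beside }\Gamma,\qquad\text{and then}\quad \Delta=2\int_\Gamma|h'||dk|. \tag{14}
$$

Call $(\alpha,\beta)$ *admissible* in this case. One positive face then borders the real axis, and the other borders the imaginary axis above $iy_2$. By (12), $v>0$ on $[\beta_1,\beta)$. So the first of these faces touches $\beta$ and the second touches $\alpha$. If $\alpha_2=\beta_2$, the same argument would make the first face touch $\alpha$ as well. Hence $\beta_2<\alpha_2$.

**Step 3: the case $\ell=0$, $s>0$.** Now $\beta=b\in[0,s]$, and (5) determines $\alpha$ from $b$. By (13), $\mu<0$ at $b=0$ and $\mu=s$ at $b=s$.

The polynomial $\partial_bP$ has degree at most one, which forces $\partial_bP=-2|b-\alpha|^2(k-b)$. Therefore
$$
\partial_b\sqrt{P(iy)}=|b-\alpha|^2\,(|\alpha|^2-y^2-2i\alpha_1y)^{-1/2},
$$
and $\partial_b\mu>0$. So $\mu=0$ has exactly one root $b\in(0,s)$. Near this root $\mu$ is analytic in $(s,\beta_1,\beta_2^2)$. Nearby solutions therefore satisfy $\alpha=\alpha(s,0)+O(\ell)$.

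In the count of Step 2 the only possible ends are now $b$, $i$ and $s+i\infty$. So $\alpha$ is joined to all three, and $\Gamma$ is the edge from $b$. Since $h'<0$ on $(0,\infty)\setminus\{b\}$, both faces adjacent to $\Gamma$ are negative, and $\Delta>0$. The third face is positive and borders $(i,i\infty)$.

**Step 4: the case $s=0$.** Here $\alpha_1=\beta_1=0$. The substitution $y=\sin(\psi/2)$ gives
$$
\ell=\int_0^{\arcsin\sqrt m}\sqrt{m-\sin^2\psi}\,d\psi=\mathbf E(m)-(1-m)\mathbf K(m).
$$
This increases from $0$ to $1=\ell_c(0)$ as $m$ goes from $0$ to $1$. By inspection of $h'$, we have $\Gamma=[\beta,\alpha]$, $v<0$ beside $\Gamma$, and $v>0$ on the rest of the positive imaginary axis.

**Step 5: limits of admissible pairs.** Let admissible pairs converge, with limiting values $s\in(0,\sqrt2)$ and $\ell>0$. We claim that the limit is either admissible or equal to $(k_s,k_s)$. In the second case $th'=\theta'$, so $\ell=\ell_c(s)$.

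By Step 1, $\beta_2$ stays away from zero. By (5), $\alpha=\beta$ forces $\alpha=k_s$. If the two limits differ, (14) bounds $\Delta$ from below. It remains to exclude that one root tends to a point $iy_0$. In that case $0<y_0<1$, and the other limit has real part $s>0$.

By (13), the limit of $v(iy)$ then decreases strictly on $(0,y_0)$ and increases strictly on $(y_0,1)$. It vanishes at $y_0$, because $|v|$ is uniformly Lipschitz near $iy_0$. Hence $y_1,y_2\to y_0$.

The face bordering $[iy_1,iy_2]$ is negative. The rest of its boundary is therefore a level arc containing $\Gamma$, along which $\operatorname{Re}\int h'$ is monotone. This gives
$$
\frac\Delta2\le\Big|\int_{iy_1}^{iy_2}h'\,dk\Big|\to0,
$$
a contradiction.

**Step 6: continuation.** At an admissible pair, and at the pairs of Step 4 with $0<m<1$, the map $(p_0,p_1)\mapsto(\operatorname{Im}\Delta,\ell)$ has nonzero Jacobian. Indeed, a variation $\dot P$ gives $\dot h'dk=-2\dot P\,dk/R$, a holomorphic differential on the curve $R^2=(k^2+1)P$. If $\operatorname{Im}\dot\Delta=\dot\ell=0$, its integrals between branch points are real. Then all its periods are real, and so it vanishes.

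For fixed $s>0$, the admissible pairs thus form a curve on which $\ell$ is a local coordinate. By compactness and Step 5, $\ell$ maps each component onto $(0,\ell_c)$. Each component tends to $(k_s,k_s)$ as $\ell\to\ell_c$.

Near $(k_s,k_s)$, $\Delta$ is a loop integral around both roots. At that point it vanishes, and
$$
\dot\Delta=-4\pi i\,\frac{\dot p_0+\dot p_1k_s}{(k_s-\bar k_s)\lambda(k_s)}.
$$
So $(p_0,p_1)\mapsto\Delta\in\mathbb C$ is a local diffeomorphism, and exactly one arc with $\Delta>0$ leaves this point. There is therefore exactly one component, which proves existence and uniqueness.

Limits as $\ell\to0$ or $s\to0$ must be the unique pairs of Steps 3 and 4, which gives continuity. Analyticity follows from the implicit function theorem. ∎

Since $\oint_Bh'=0$, the function $h$ in (9) is single valued off $B\cup\bar\Gamma\cup J\cup\Gamma$. It satisfies $h^*=h$ and $v=\ell+\operatorname{Im}h$. Its jump relations are
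$$
h_++h_-=0\ \text{ on }B,\qquad h_++h_-=2h(\alpha)\ \text{ on }\Gamma,\qquad h_+-h_-=\Delta\ \text{ on }J .
$$

## Appendix B: Contours and the exceptional set

Write $\langle d\rangle=\min(d,d^2)$ for $d\geq 0$, and $J^+=[\beta_1,\beta]$.

**Lemma 1.** *Let $p\in\mathcal D$, and let $\mathcal O'$ be a neighborhood of $\Gamma(p)$. For $(s,\ell)$ near $p$ there are the following contours in a fixed strip of $\mathbb C^+$:*

- *arcs $\Lambda_\pm$ from $\beta$ to $\alpha$, to the left and right of $\Gamma$, bounding a lens in $\mathcal O'$;*
- *an arc $\gamma$ from $\alpha$ that passes to the right of and above $i$, and ends in a horizontal half-line going left;*
- *an arc $\gamma'$ from $\beta_1$ that ends in a horizontal half-line going right.*

*Together with $J^+$, they meet only at endpoints and stay away from $B$. Their length inside any disk is at most $C$ times its radius. Moreover,*
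$$
\begin{aligned}
v&\le-c\operatorname{dist}(k,\{\alpha,\beta\})^2&&\text{on }\Lambda_\pm,&\qquad v&\ge c|k-\beta|^2&&\text{on }J^+,\\
v&\ge c\langle|k-\alpha|\rangle&&\text{on }\gamma,&\qquad \operatorname{Im}h&\le-c\langle|k-\beta_1|\rangle&&\text{on }\gamma'.
\end{aligned} \tag{15}
$$

*Proof.* The bound on $J^+$ follows by integrating (12).

At $p$, choose $\Lambda_\pm$ in the negative regions beside $\Gamma$. Run $\gamma$ through the positive region at $\alpha$ to a point $iy_*$, and then horizontally to the left. For large $y_*$, $v$ increases along this half-line at the rate $4y_*+O(k^{-2})$.

Take all arcs straight near $\alpha$ and $\beta$, in directions interior to the sign sectors. For nearby parameters, translate these straight pieces with the endpoints and adjust the rest slightly, keeping the cut inside the lens. Near a simple root $z$ of $P$, $h-h(z)$ is a nonvanishing multiple of $(k-z)^{3/2}$. So the bounds persist near simple roots, and by continuity they persist away from the endpoints.

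If $p$ has $\ell=0$, the point $\beta$ needs a separate argument. In a small fixed disk around $b$,
$$
h'=-\eta(k)\sqrt{(k-\beta)(k-\bar\beta)},\qquad |\eta|\asymp1,\quad|\arg\eta|\le\pi/32,
$$
with the root positive on the real axis. Let $\Lambda_-$ leave $\beta$ at the angle $3\pi/8$. Along this ray, the root times $dk$ has argument in $[3\pi/4,13\pi/16]$, and the root has modulus at least $|k-\beta|$. Hence $v\le-c|k-\beta|^2$, uniformly as $\beta_2\to0$. The ray $\Lambda_+$, at the angle $5\pi/8$, is treated symmetrically.

Let $\gamma'$ leave $\beta_1$ at the angle $\pi/8$ and turn horizontal at a small fixed height. Between $\gamma'$ and the real axis we have $\operatorname{Re}h'\le-c|k-\beta_1|$. Inside the disk just considered, this follows from the last display. Elsewhere it follows from $h'\le-c(1+|k|)$ on the real axis. Vertical integration gives the bound on $\gamma'$.

Finally, the harmonic continuation of $v$ from $\Lambda_+$ through the lens is positive on $\Lambda_-$. Its zero set therefore joins $\beta$ to $\alpha$ inside the lens. By uniqueness, this arc is $\Gamma$. ∎

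Lemma 1 shows that $\mathcal X$ is relatively closed. To see that it has measure zero, fix one of the countably many zeros $k_*$ of $F$ in the open quadrant. For $s,\ell>0$, the difference $h(k)-h(\alpha)$ is defined in the quadrant up to sign and multiples of $\Delta$. Hence
$$
\chi(k)=\cos\big(2\pi(h(k)-h(\alpha))/\Delta\big)
$$
is analytic in the quadrant and real analytic in $(s,\ell)$. If $k_*\in\Gamma$, then $\operatorname{Im}\chi(k_*)=0$. It suffices to show that $\operatorname{Im}\chi(k_*)$ does not vanish identically.

As $\ell\to\ell_c(s)$, we have $\Delta\to0$ and
$$
h(k_*)-h(\alpha)\to d(s):=(\theta(k_*)-\theta(k_s))/t.
$$
Here $d'(s)=4\lambda(k_*)-4\lambda(k_s)$, and $\lambda(k_s)$ moves from $1/\sqrt2$ to $\sqrt{3/2}$ through nonreal values. So $\operatorname{Re}d\cdot\operatorname{Im}d\ne0$ for some $s$. For that $s$, the identity $\operatorname{Im}\cos(a+ia')=-\sin a\sinh a'$ shows that $\operatorname{Im}\chi(k_*)$ oscillates as $\ell\to\ell_c$.

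## Appendix C: The model problem and the function $g$

The amplitude formula in the next lemma is due to Bertola and Tovbis [13]. We include a proof because we need the bound (16), which is uniform as $\beta_2\to0$.

**Lemma 2.** *The matrices $Y$, $Y^{\rm ell}$ and $Y^{\rm br}$ exist, are unique, and depend continuously on their parameters. In $\mathbb C^+$,*
$$
\|Y(k)^{\pm1}\|\le\prod_{z\in\{i,\alpha,\beta\}}\Big|\frac{k-\bar z}{k-z}\Big|^{1/4}. \tag{16}
$$
*The same bound holds for $Y^{\rm ell}$ without the factor $z=\beta$. Moreover, $\max_{\Omega_1,\Omega_2}|\mathcal Q|=1+\alpha_2+\beta_2$.*

*Proof.* The monodromy at each branch point $z$ has eigenvalues $\pm i$. So there is a local solution of determinant one, equal to $(k-z)^{\sigma_3/4}$ times a piecewise constant matrix. For $Y^{\rm br}$, the pole conditions prescribe the local solutions at $k_s$ and $\bar k_s$.

These local solutions define a rank-two bundle of degree zero on the sphere. By the Birkhoff–Grothendieck theorem, the problem is solvable unless it has a nonzero row solution $y$ vanishing at infinity. For such a row, $yy^*$ has no jumps and only removable singularities, and it decays. So $yy^*=0$. On the real axis $yy^*=|y|^2$, and hence $y=0$.

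Liouville's theorem gives uniqueness, $\det Y=1$ and $Y^*Y=I$. Continuity follows by perturbing the local solutions.

The jumps (8) are constant and unitary, so $\log\|Y\|$ is subharmonic away from the branch points. It vanishes on the real axis and at infinity. The maximum principle gives (16), since $\|Y^{-1}\|=\|Y\|$.

Write $Y=I+Y_1/k+\dots$, where $Y_1$ is traceless and anti-Hermitian. Letting $k\to i\infty$ in (16) gives $|\mathcal Q|\le2\|Y_1\|\le1+\alpha_2+\beta_2$. Equality holds at $(\Omega_1,\Omega_2)=(-\pi/2,\pi)$, where $Y=\prod_z\big((k-\bar z)/(k-z)\big)^{\sigma_1/4}$. ∎

**Lemma 3.** *Let $p\in\mathcal D\setminus\mathcal X$. For small $\varepsilon$ and $(s,\ell)$ near $p$ with $\ell>0$, the real constants $\varphi_1,\varphi_2$ are uniquely determined. The function $g=g^*$ has a finite limit at infinity, and $|\operatorname{Im}g|\le C$.*

*Proof.* Choose a Jordan neighborhood $\mathcal O$ of $\Gamma(p)$ whose closure avoids $B$ and the zeros of $F$. Apply Lemma 1 with $\mathcal O'\Subset\mathcal O$. By (2), $\log(r/\varepsilon)$ is analytic and uniformly bounded in $\mathcal O$.

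The Plemelj formulas give
$$
g_++g_-=0\ \text{ on }B,\qquad g_++g_-=\omega\ \text{ on }\Gamma\cup\bar\Gamma,\qquad g_+-g_-=\omega\ \text{ on }J\cup(\beta_1,\infty).
$$
By symmetry, the two moments are purely imaginary. They thus give two real equations for $\varphi_1,\varphi_2$, and these make $g(\infty)$ finite.

A solution of the homogeneous system gives a function $g$ for which $|\operatorname{Im}g|$ is bounded, subharmonic in $\mathbb C^+$ and zero on $\mathbb R$. Then $g$ is constant, and the jump on $B$ forces $g=0$. So the system is nonsingular.

Now put $w=\operatorname{Im}g$. The only unbounded term of $g$ is a real multiple of $\log(k-\beta_1)$, so $S=\sup_{\mathbb C^+}|w|$ is finite. On the real axis, $|w|\le\big|\log|a_{22}|\big|\le C$.

The function $|w|$ is subharmonic in $\mathbb C^+\setminus\Gamma$. Hence $|w|\le C+\tau S$ on $\partial\mathcal O\cap\mathbb C^+$, where $\tau<1$ bounds the harmonic measure of the fixed set $\overline{\mathcal O'}$ seen from there. The function $|w-\frac12\log|r/\varepsilon||$ is subharmonic in $\mathcal O\cap\mathbb C^+$, including across $\Gamma$. Hence $|w|\le C'+\tau S$ in $\mathcal O\cap\mathbb C^+$, and so in all of $\mathbb C^+$. It follows that $S\le C'/(1-\tau)$. ∎

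## Appendix D: Proof of the Theorem

We use the standard small-norm estimate [14]. Suppose that $H\to I$ at infinity and $H_+=H_-(I+w)$, with $\|w\|_\infty$ small. Then the $1/k$ coefficient of $H$ is
$$
O(\|w\|_1+\|w\|_2^2)=O(\|w\|_1).
$$
The constants depend only on the $L^2$ norm of the Cauchy operator on the contour. By David's theorem [20], this norm is bounded in terms of the constant in the length condition of Lemma 1.

### Part (iii)

By compactness it suffices to work near one point $p\in\mathcal K$, with the contours of Lemma 1.

*Deformation.* Let $D_0$ be the part of $\mathbb C^+$ to the left of $J^+\cup\Gamma\cup\gamma$. Let $D_2$ be the part below $\gamma'$, and $D_1$ the rest. Define
$$
\Psi=\phi^R\ \text{ in }D_0,\qquad \Psi=\phi^RU(-r)\ \text{ in }D_1,\qquad \Psi=\phi^La_{22}^{\sigma_3}\ \text{ in }D_2 .
$$
Multiply $\Psi$ on the right by $L(-1/r)$ in the left half of the lens, and by $L(1/r)$ in the right half. Extend it to the lower half-plane by $\Psi^*\Psi=I$.

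The region $D_0$ contains a fixed neighborhood of $i$. By (2), $a_{22}$ has no zeros in $D_1\cup D_2$. So $\Psi$ has no poles, whether or not there is discrete spectrum.

Put $\Theta=th+g$ and $Z=e^{i\Omega_0\sigma_3}\Psi e^{-i\Theta\sigma_3}$. Far out, $\operatorname{Im}\theta\ge0$ in $D_0$ and $\operatorname{Im}\theta\le0$ in $D_2$. Hence (2) and (3) give $Z\to I$, and
$$
q=-2ie^{-2i\Omega_0}\lim_{k\to i\infty}kZ_{12}. \tag{17}
$$

We have $U(r)=L(1/r)W(r)L(1/r)$ and $e^{2ith(\alpha)}=\varepsilon^{-1}e^{2it\operatorname{Re}h(\alpha)}$. With the jump relations of $h$ and $g$, these give the following jumps of $Z$ in $\mathbb C^+$.

| Contour | $Z_-^{-1}Z_+$ | Deviation from the jump of $Y$ |
|---|---|---|
| $B$ | $-i\sigma_1$ | $0$ |
| $\Gamma$ | $W(e^{i\Omega_1})$ | $0$ |
| $J^+$ | $e^{-i\Omega_2\sigma_3}U(re^{2i\Theta_+})$ | $O(e^{-2tv})$ |
| $\gamma$ | $U(re^{2i\Theta})$ | $O(e^{-2tv})$ |
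| $\Lambda_\pm$ | $L(e^{-2i\Theta}/r)$ | $O(e^{2tv})$ |
| $\gamma'$ | $L(-a_{21}a_{22}e^{-2i\Theta})$ | $O(\varepsilon e^{2t\operatorname{Im}h})$ |

The last column uses (2), Lemma 3 and $\varepsilon=e^{-2t\ell}$. On $(\beta_1,\infty)$ the jump $|a_{22}|^{2\sigma_3}$ of $\Psi$ is cancelled by that of $g$. So $Z$ has no jump on the real axis.

*Local solutions.* Take a disk of small fixed radius $\rho$ at $\alpha$, and a disk of radius $\rho\beta_2$ at $\beta$. In the disk centered at $z\in\{\alpha,\beta\}$, put
$$
\tfrac23\zeta^{3/2}=-it\big(h-h(z)\big),\qquad \delta=(r/\varepsilon)^{1/2}e^{ig+it\operatorname{Re}h(z)} .
$$
For $z=\beta$, the value $h(\beta)$ is taken on the same side of $J\cup\Gamma$ as $k$.

The map $\zeta$ is conformal and sends $\Gamma$ to the negative axis. This holds uniformly at $\beta$, as one sees in the variable $(k-\beta)/\beta_2$. On the circle around $\alpha$ we have $|\zeta|^{3/2}\asymp t$. On the circle around $\beta$ we have
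$$
|\zeta|^{3/2}\asymp t\beta_2^2\asymp N,
$$
however large $t$ is. By Lemma 3, $\delta^{\pm1}$ is uniformly bounded.

Let $\mathcal A(\zeta)$ be the standard Airy matrix [21]. With rays oriented from left to right, its jumps are $U(1)$ on $\mathbb R_+$, $W(1)$ on $\mathbb R_-$ and $L(1)$ on $\arg\zeta=\pm2\pi/3$. It is bounded at $0$, and
$$
\mathcal A\,e^{\frac23\zeta^{3/2}\sigma_3}=\zeta^{-\sigma_3/4}A_0\big(I+O(\zeta^{-3/2})\big),\qquad A_0=(I+i\sigma_1)/\sqrt2 .
$$
We move its three triangular jumps, within their sectors of decay, onto the images of our contours. At $\alpha$ define
$$
Y^{\rm loc}=\big[\,Y\delta^{\sigma_3}A_0^{-1}\zeta^{\sigma_3/4}\big]\,\mathcal A(\zeta)\,e^{\frac23\zeta^{3/2}\sigma_3}\delta^{-\sigma_3}.
$$
At $\beta$ the orientations are reversed, so we conjugate $\mathcal A$ and $A_0$ by $\sigma_3$.

The matrix $Y\delta^{\sigma_3}$ has the jump $W(1)$ on $\Gamma$ and no jump on $J$. So the bracket is analytic in the disk. Since $e^{\frac23\zeta^{3/2}}/\delta=r^{-1/2}e^{-i\Theta}$, the matrix $Y^{\rm loc}$ has exactly the jumps of $Z$. By (16), $Y^{\pm1}$ is bounded on both circles. Therefore $Y^{\rm loc}Y^{-1}-I$ is $O(1/t)$ on the circle at $\alpha$ and $O(1/N)$ on the circle at $\beta$.

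*Error.* Let $H=Z(Y^{\rm loc})^{-1}$ in the disks and $H=ZY^{-1}$ elsewhere, extended by symmetry. Its singularities at the branch points are removable. It jumps only on the circles and on the parts of $J^+,\gamma,\gamma',\Lambda_\pm$ outside the disks, together with their conjugates. The matrices $Y^{\pm1}$ are bounded on all of these.

By (15), the table and $t\ge cN$, the jump $I+w$ of $H$ satisfies
$$
\|w\|_\infty\le\frac CN,\qquad \|w\|_1\le C\Big(\frac1t+\frac{\beta_2}{N}+\frac{e^{-cN}+\varepsilon}{\sqrt t}\Big)\le\frac{C}{\sqrt{tN}} .
$$
The last inequality uses $\beta_2\asymp\sqrt{N/t}$. The small-norm estimate and (17) now give (11).

### Part (i)

Write $k=\sinh(a+i\psi)$, so that $\lambda=\cosh(a+i\psi)$ and
$$
-\operatorname{Im}\theta/t=\cosh2a\,\sin2\psi-4s\sinh a\,\sin\psi . \tag{18}
$$
The $\psi$-derivative of (18) is a quadratic in $\cos\psi$ with exactly one positive root.

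For $s<\sqrt2$, take the quarter ellipse $a=\text{const}$, $0\le\psi\le\pi/2$, through $k_s$. On it, (18) has the unique and nondegenerate maximum $\ell_c$, attained at $k_s$. For $s\ge\sqrt2$, take $\sinh a=1/\sqrt2$, on which (18) is nonpositive.

Continue the path up the imaginary axis to $2i$ and then horizontally to the left. On these pieces $\operatorname{Im}\theta\ge0$. For small $s$, bypass $i$ on the right along a small fixed circle, on which $|\theta|/t\le\ell_c/2$. Call the resulting path $\Sigma$.

Put $\Psi=\phi^R$ to the left of $\Sigma$ and $\Psi=\phi^RU(-r)$ to its right, extend by symmetry, and let $Z=\Psi e^{-i\theta\sigma_3}$. Apart from the jump on $B$, $Z$ has the jump $U(re^{2i\theta})$ on $\Sigma$ and the symmetric one on $\bar\Sigma$. On the real half-line to the right of $\Sigma$ it has the jump $L(-r^*e^{-2i\theta})U(-re^{2i\theta})$.

By (2), the jump of $H=ZE^{-1}$ differs from $I$ by $O(G)$ in $L^1\cap L^\infty$. Hence $q=1+O(G)$.

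### Part (ii)

The hypotheses imply $t\asymp N$. Keep the matrix $Z$ of part (i), fix a small $\rho$, and put
$$
\nu(k)=\frac1{2\pi i}\int_{\Sigma\cap\{|z-k_s|<2\rho\}}\frac{r(z)e^{2i\theta(z)}}{z-k}\,dz .
$$
Then $ZU(-\nu)$ is analytic in $|k-k_s|<\rho$. On the boundary circle, Laplace's method gives
$$
\nu=\frac{\kappa}{k_s-k}+O(Gt^{-3/2})=\frac{\kappa}{k_s-k}+O(1/N).
$$
This is uniform where the circle meets $\Sigma$, because the density is analytic and exponentially small there.

The constant $\kappa=O(G/\sqrt t)$ is bounded. By Lemma 2, $Y^{\rm br}$ is therefore bounded away from its singular points. Define $H=Z(Y^{\rm br})^{-1}$ outside the disk and
$$
H=ZU(-\nu)\big[Y^{\rm br}U(\kappa/(k-k_s))\big]^{-1}
$$
inside it, and extend by symmetry. The jump of $H$ is $I+O(1/N)$ on the circles. Elsewhere it differs from $I$ by $O(Ge^{-ct}+\varepsilon)$ in $L^1\cap L^\infty$. The small-norm estimate gives (ii). ∎
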